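\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\h}{\mathbf H}
\newcommand{\mc}{\mathcal}
\newcommand{\mk}{\mathfrak}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\la}{\lessapprox}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Av}{Av}

\begin{document}
\title[Siegel cusp forms of large level and their sizes]{A power saving for the sup-norm of Siegel eigenforms of degree two, and the size of the Bergman kernel: level aspect}
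\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $L^2$-normalized Siegel Hecke cusp form of degree $2$, weight $k\ge2$ and square-free level $N$ has sup-norm $O_k(N^{-\delta})$ for an absolute $\delta>0$. The bound is unconditional and holds on the whole Siegel half space.

We also find the $L^\infty$-size of the full space of cusp forms of square-free level in every degree $n$. For even $k>2n$, the supremum of its Bergman kernel has exact order $N^{\lfloor n^2/4\rfloor/2}$; it had been conjectured to be bounded. The large values occur near the intermediate cusps. In degree $2$ we overcome them by a large sieve inequality for a sparse set of Fourier coefficients.
\end{abstract}
\maketitle

\section{Introduction}
The objective of this paper is a power saving in the level aspect of the sup-norm problem for holomorphic Siegel cusp forms of degree $2$. Let $S_k^{(n)}(N)$ be the space of cusp forms of degree $n$ and weight $k$ on $\Gamma_0^{(n)}(N)$. For $F$ in this space put $\widetilde F(Z)=\det(Y)^{k/2}F(Z)$, where $Z=X+iY$, and
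\[
\|F\|_\infty=\sup_{\h_n}|\widetilde F|,\qquad \|F\|_2^2=\int_{\Gamma_0^{(n)}(N)\backslash\h_n}|\widetilde F|^2\,d\mu ,\qquad d\mu=\frac{dX\,dY}{\det(Y)^{n+1}}.
\]
The \emph{size} of the space is the supremum of its Bergman kernel. With $F$ running over an orthonormal basis, it is
\[
\sup(S_k^{(n)}(N))=\sup_{Z}\sum\nolimits_F|\widetilde F(Z)|^2=\max_{F\ne0}\|F\|_\infty^2/\|F\|_2^2 .
\]
Anamby and Das \cite{AD}, who began the study of the level aspect in degree $2$, pose two questions:
\begin{enumerate}
\item[(i)] What is the order of magnitude of the size as $N\to\infty$?
\item[(ii)] How much smaller is a single Hecke eigenform?
\end{enumerate}
Their results concern the Saito--Kurokawa lifts, a subspace of dimension about $N$ in a space of dimension about $N^3$. Here we treat the whole space.

\textit{Throughout, $N$ is square-free, and a Hecke eigenform is an eigenfunction of the operators $T(\nu)$ with $(\nu,N)=1$. It need not be a newform.}

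\subsection{Some background on the level aspect}
For $n=1$ the size is $\asymp_k1$ when $k>2$ (see the first appendix of \cite{AD}). Blomer and Holowinsky \cite{BH} first proved a bound $\|f\|_\infty\ll N^{-\delta}\|f\|_2$ for newforms. The exponent was raised to $1/6-\epsilon$ by Harcos and Templier \cite{HT}, and to $1/4-\epsilon$ by Khayutin, Nelson and Steiner \cite{KNS}. In higher rank, Toma obtained power savings for certain division algebras \cite{To1}, and for prime levels on $\mathrm{PGL}(n)$ away from the cusps \cite{To2}. For Siegel forms of degree $2$ and level one, Blomer and Pohl \cite{BP} treat the eigenvalue aspect on compact sets. Comtat, Marzec-Ballesteros and Saha \cite{CMS} treat the weight aspect under GRH.

For prime $N$ and even $k>5$, the size of the Saito--Kurokawa space is $O(N^{-1+\epsilon})$ by \cite{AD}. For the full space, Das \cite[Theorems 1.5, 1.6]{Da} proves $\sup(S_k^{(n)}(N))\ll N^{n^2/2+\epsilon}$ when $k\ge2n+2$, and obtains the order $1$ for principal congruence subgroups. I know of no better bound for a general eigenform on $\Gamma_0^{(2)}(N)$. The expected answers to (i) and (ii) have been
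\begin{equation}\label{conj}
\sup(S_k^{(n)}(N))\asymp_{n,k}1,\qquad \|F\|_\infty\ll_{n,k}N^{-n(n+1)/4}\|F\|_2 ;
\end{equation}
see \cite{AD} for $n=2$ and \cite[Conjectures 1.2, 1.4]{Da} in general.

\subsection{Results on sup-norms}
Our main result is the analogue in degree $2$ of the theorem of Blomer and Holowinsky.

\begin{thm}\label{main}
There is an absolute constant $\delta_0>0$ such that, for all $k\ge2$, all square-free $N$ and all Hecke eigenforms $F\in S_k^{(2)}(N)$,
\[
\|F\|_\infty\ll_kN^{-\delta_0}\|F\|_2 .
\]
\end{thm}

This saves more than it appears to, because the best bound valid for all cusp forms is $N^{1/4}$ and not $1$. That is the case $n=2$ of our answer to (i).

\begin{thm}\label{size}
For all $n,k\ge1$ and square-free $N$,
\[
\sup(S_k^{(n)}(N))\ll_{n,k}N^{\frac12\lfloor n^2/4\rfloor}.
\]
If $k>2n$ is even and $N$ is large enough, the matching lower bound holds.
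\end{thm}

The space has an orthonormal basis of eigenforms, and its dimension is at most a constant times the index of $\Gamma_0^{(n)}(N)$. Hence we get the following.

\begin{cor}
For even $k>2n$ and large square-free $N$, some Hecke eigenform $F\in S_k^{(n)}(N)$ satisfies $\|F\|_\infty\gg N^{(\lfloor n^2/4\rfloor-n(n+1))/4-\epsilon}\|F\|_2$. Both statements in \eqref{conj} are false for every $n\ge2$.
\end{cor}

For $n\ge 2$ the lower bound also rules out the uniformity in the subgroup announced in the preprint \cite{KM}. Our $\delta_0$ is effective but very small, whereas the corollary leaves room for exponents up to $5/4$. For $n\ge3$ we prove nothing about individual eigenforms beyond what follows from Theorem~\ref{size}.

\subsection{Discussion about the proofs}
We work at a point $Z$ where $|\widetilde F|$ is largest. Each rational isotropic subspace $E$ has a height $h(E)$ at $Z$, which is small when $Z$ is near the corresponding cusp. Cuspidality forces $h(E)\gg1$. The upper bound in Theorem~\ref{size} follows by applying the reduction theory of Stuhler and Grayson \cite{Gr} to a lattice over $\Q(\sqrt N)$. In degree $2$, the factor $N^{1/2}$ in the lower bound is the theta factor that Anamby and Das meet in their estimate for Jacobi forms.

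For Theorem~\ref{main} we also attach to each isotropic plane $E$ a number $y(E)$, which is $\det(Y)^{1/2}$ in suitable coordinates at $E$. With small constants $\eta<\eta_1$ there are three regions.

\begin{center}\medskip
\begin{tabular}{|l|l|l|}\hline
\textit{Region}&\textit{Condition}&\textit{Method}\\\hline
Siegel&some plane has $y(E)\ge N^\eta$ or $h(E)\le N^{1/10}$&sparse large sieve\\\hline
Klingen&otherwise, and some line has $h(\ell)\le N^{\eta_1}$&Poisson summation\\\hline
Bulk&all other points&counting in subalgebras\\\hline
\end{tabular}\medskip
\end{center}

\subsubsection{The Siegel region}
This is the main difficulty. The Bergman kernel can be as large as $y=y(E)$, and $y$ goes up to $N^{1/2}$. So we need an amplifier supported on more than $y$ primes. We relate the Fourier coefficient at $T$ to those at $pT$, $p^2T$ and the forms of index $p$ in $T$. The usual large sieve by covering (see \cite{Du}) then fails, because the horospheres carrying these coefficients overlap themselves many times. We keep the overlap multiplicity as a weight. Its Fourier coefficients are supported on certain lattices, and we show that these lattices contain few differences of our frequencies.

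\subsubsection{The Klingen region and the bulk}
Here we use the amplification method of Iwaniec and Sarnak \cite{IS}. As in \cite{BP}, the amplifier is made from $T(p^j)$ with $j\le4$. Matrices of small height generate a proper subalgebra, an idea used in \cite{SV} and \cite{To1}. Our subalgebra may have a radical, and the heights control it.

\section{Notation and preliminaries}
Implied constants may depend on $n$, $k$ and on fixed small exponents. In proving upper bounds we may assume that $N$ is large and $\|F\|_2=1$. We write $e(x)=e^{2\pi ix}$, $G=\mathrm{Sp}_n(\R)\subset \mathrm{GL}_{2n}(\R)$ and $\Gamma=\Gamma_0^{(n)}(N)$.

\subsection{Lattices and heights}
Let $V=\Q^{2n}$, with symplectic form $\omega$, standard basis $e_1,\dots,e_n,f_1,\dots,f_n$ and adjoint involution $x\mapsto x^*$ on $\End(V)$. Put
\[
\Lambda=\Z^{2n},\qquad\Lambda'=\Z^n\oplus N\Z^n,\qquad\mc O=\End(\Lambda)\cap\End(\Lambda'),\qquad\mc O(\nu)=\{\gamma\in\mc O:\gamma^*\gamma=\nu\}.
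\]
Then $\mc O^*=\mc O$, $\Gamma=\mc O(1)$ and $\omega(\Lambda',\Lambda')\subset N\Z$. For $p\mid N$, the image $W_p$ of $\Lambda'$ in $\Lambda/p\Lambda$ is Lagrangian.

A point $Z=g\cdot i1_n$ defines the Euclidean norm $|v|=\|g^{-1}v\|$ on $V_\R$, and the Hilbert--Schmidt norm $|x|=\|g^{-1}xg\|=|x^*|$ on $\End(V_\R)$. The \emph{height} of a subspace $E\subset V$ is
\[
h(E)=h_Z(E)=\covol(E\cap\Lambda)\covol(E\cap\Lambda').
\]
Let $\ell$ be a line, and let $v$, $v'$ generate $\ell\cap\Lambda$, $\ell\cap\Lambda'$. The elements of $\mc O$ with image in $\ell$ that kill $\ell^\perp$ are the integer multiples of
\begin{equation}\label{tau}
\tau_\ell:x\mapsto\omega(v,x)v',\qquad\text{and}\qquad|\tau_\ell|=h(\ell).
\end{equation}
For $n=2$, the images of $\Lambda\cap\ell^\perp$ and $\Lambda'\cap\ell^\perp$ in $\ell^\perp/\ell$ form a pair of the same kind with $n=1$. For a plane $\ell\subset E\subset\ell^\perp$ we have
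\begin{equation}\label{mult}
h(E)=h(\ell)h(E/\ell).
\end{equation}

\subsection{Hecke operators}
Put $\varphi(g)=(F|_kg)(i1_n)$, so that $|\varphi(g)|=|\widetilde F(Z)|$. By the mean value property there is $\psi_0\in C_c^\infty(G)$, depending only on $n$ and $k$, with
\begin{equation}\label{mean}
\varphi(g)=\int_G\varphi(gx)\overline{\psi_0(x)}\,dx\qquad(g\in G).
\end{equation}
For $(\nu,N)=1$ let $T(\nu)f(x)=\sum_{\gamma\in\Gamma\backslash\mc O(\nu)}f(\gamma x/\sqrt\nu)$. These operators are self-adjoint on $L^2(\Gamma\backslash G)$ and multiplicative in $\nu$. For $n=2$ let $\lambda(\nu)$ be the eigenvalue of $\nu^{-3/2}T(\nu)$. Shimura's formula \cite{Sh} (see also \cite{An}) reads
\begin{equation}\label{shim}
\sum\nolimits_{j\ge0}\lambda(p^j)x^j=(1-x^2/p)/Q_p(x),
\end{equation}
where $Q_p(x)=1+\dots+x^4$ is the normalized spinor polynomial. Solving for $Q_p$ and comparing coefficients of $x^4$ gives
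\begin{equation}\label{lower}
\max\nolimits_{1\le j\le4}|\lambda(p^j)|\gg1 .
\end{equation}

\subsection{The position of the maximum}
\begin{lem}\label{max}
If $|\widetilde F|$ attains its maximum at $Z$, then $h_Z(E)\gg1$ for all isotropic $E\subset V$.
\end{lem}
\begin{proof}
After a rational symplectic change of basis, $E=\lan e_1,\dots,e_r\ran$. Let $Y_E^{-1}$ be the upper left $r\times r$ block of $Y^{-1}$; it is the Gram matrix of $|\cdot|$ on $E$. Let $T>0$ be the upper left $r\times r$ block of a matrix in the support of the Fourier expansion of $F$.

For $v\in E\cap\Lambda$ and $v'\in E\cap\Lambda'$, the translation $x\mapsto x+\omega(v,x)v'+\omega(v',x)v$ lies in $\Gamma$. Hence $2v^tTv'\in\Z$. Taking a determinant over bases of the two lattices gives $\det(2TY_E)h(E)\ge1$, so that $\tr(TY_E)\ge\theta:=\frac r2h(E)^{-1/r}$.

Thus $e(-\theta w)F(Z+w\,\mathrm{diag}(Y_E,0))$ is holomorphic and bounded for $\mathrm{Im}(w)\ge-1/2$. On the boundary line, the imaginary part of the argument has determinant $2^{-r}\det Y$. The Phragm\'en--Lindel\"of principle gives $\|F\|_\infty\le2^{rk/2}e^{-\pi\theta}\|F\|_\infty$, so $\theta\ll1$.
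\end{proof}

\section{Size of the space of cusp forms of degree $n$}
We prove Theorem~\ref{size}. Put $\beta=\frac12\lfloor n^2/4\rfloor$.

\subsection{The lower bound}
For $k>2n$, Godement's formula \cite[\S6]{Kl} expresses the Bergman kernel at $g\cdot i1_n$ as a positive constant times $\sum_{x\in g^{-1}\Gamma g}\kappa_0(x)$, where
\[
\kappa_0(x)=\det\big((x\cdot i1_n+i1_n)/2i\big)^{-k}\det(Ci+D)^{-k},\qquad x=\smat ABCD .
\]
The function $\kappa_0$ is integrable, and $|\kappa_0(xx')|\asymp|\kappa_0(x)|$ for $x'$ in a compact set.

Let $j=\lfloor n/2\rfloor$. Choose $\sigma\in\mathrm{Sp}_n(\Z)$ such that $\sigma^{-1}\Gamma\sigma$ is the stabilizer of $\lan f_1,\dots,f_j,e_{j+1},\dots,e_n\ran$ modulo $N$. Put $s=\sqrt N$ and $g=\sigma\,\mathrm{diag}(s1_j,1_{n-j},s^{-1}1_j,1_{n-j})$. In blocks of sizes $j,n-j,j,n-j$,
\[
g^{-1}\Gamma g=G\cap\begin{pmatrix}\Z&s\Z&\Z&s^{-1}\Z\\s\Z&\Z&s^{-1}\Z&\Z\\N\Z&s\Z&\Z&s\Z\\s\Z&N\Z&s\Z&\Z\end{pmatrix}.
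\]
Let $L_s$ be the lattice of symmetric matrices in $\smat{\Z}{s^{-1}\Z}{s^{-1}\Z}{\Z}$; its covolume is $\asymp N^{-\beta}$. Every element of $g^{-1}\Gamma g$ of norm less than $s$ lies in the subgroup $L_s\rtimes(\mathrm{GL}_j(\Z)\times\mathrm{GL}_{n-j}(\Z))$. So any left translate of a fixed compact set contains $O(N^\beta)$ elements of $g^{-1}\Gamma g$. By the integrability of $\kappa_0$, the elements outside the subgroup contribute $o(N^\beta)$.

By the Lipschitz formula, for even $k$ the subgroup contributes a positive constant times
\[
N^\beta\sum\nolimits_U\sum\nolimits_{T>0}\det(T)^{k-\frac{n+1}2}e^{-2\pi\tr T(1+UU^t)},
\]
where $U$ runs over $\mathrm{GL}_j(\Z)\times\mathrm{GL}_{n-j}(\Z)$ and $T$ over the dual of $L_s$. All terms are positive, and $U=T=1_n$ gives $\gg N^\beta$.

\subsection{The upper bound}
Let $Z$ be as in Lemma~\ref{max}. By \eqref{mean} and Cauchy--Schwarz, $\|F\|_\infty^2\ll\#\{\gamma\in\Gamma:|\gamma-1|\le c\}$ for a small fixed $c$. On this set $\gamma\mapsto\gamma-\gamma^*$ is injective. By Minkowski's second theorem, it therefore suffices to prove
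\begin{equation}\label{goal}
\covol(S\cap\mc O)\gg N^{-\beta}\qquad\text{for every subspace }S\subset\{x\in\End(V):x^*=-x\}.
\end{equation}

We use Hermitian lattices over the ring of integers $\mk o$ of $\Q(\sqrt N)$, with Arakelov degrees divided by the degree of the field. Chen \cite[Theorem 1.1]{Ch} proves, over any number field, that maximal slopes satisfy
\begin{equation}\label{chen}
\hat\mu_{\max}(\mc V_1\otimes\mc V_2)\le\hat\mu_{\max}(\mc V_1)+\hat\mu_{\max}(\mc V_2)+\log(\mathrm{rk}\,\mc V_1\cdot\mathrm{rk}\,\mc V_2).
\end{equation}

Let $\mc V=\mk o\Lambda'+\sqrt N\mk o\Lambda$, with the norm $|\cdot|$ at both infinite places. For $p\mid N$ we have $\mc V_p=\Lambda'_p\oplus\sqrt N\Lambda_p$. Hence the sublattice of $\mc V$ cut out by $E\subset V$ has degree $-\frac12\log h(E)$.

Let $(V^a)_{a\in\R}$ be the decreasing Harder--Narasimhan filtration of $\mc V$, indexed by slopes. It is Galois stable, so it is defined over $\Q$. The form $\omega/\sqrt N$ is perfect on $\mc V$. So the filtration is self-dual, and its slopes are symmetric about $-\frac14\log N$. If it is non-trivial, its smallest non-zero member is isotropic, and Lemma~\ref{max} bounds the largest slope by $O(1)$. Thus all slopes lie in an interval of length $\vartheta=\frac12\log N+O(1)$.

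Put $S^t=\{x\in S:xV^a\subset V^{a+t}\text{ for all }a\}$, and let $\mc S$ be the sublattice of $\End(\mc V)$ cut out by $S$. By \eqref{chen}, each $\Hom(\mathrm{gr}^a\mc V,\mathrm{gr}^{a+t}\mc V)$ has maximal slope at most $t+O(1)$. Therefore
\begin{equation}\label{deg}
\widehat\deg\,\mc S\le\int_0^\vartheta\dim S^t\,dt+O(1).
\end{equation}

For $p\mid N$, let $r_p$ be the dimension of the kernel of $(S\cap\mc O)/p\to\End(W_p)$. An element $x$ of this kernel is skew, so it also acts as zero on $\Lambda_p/\Lambda'_p$. Hence $x\mc V_p\subset\sqrt N\mc V_p$. It follows that
\begin{equation}\label{index}
-\log\covol(S\cap\mc O)\le\widehat\deg\,\mc S-\tfrac12\sum\nolimits_{p\mid N}r_p\log p .
\end{equation}

The reductions of the lattices $V^a\cap\Lambda$ induce a filtration of $W_p$. Its jumps $s_1,\dots,s_n$ lie in an interval of length $\vartheta$. The elements of $S^t\cap\mc O$ shift this filtration by $t$, so $\dim S^t\le r_p+\#\{(i,j):s_i-s_j\ge t\}$. The integral in \eqref{deg} is thus at most
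\[
r_p\vartheta+\sum\nolimits_{i<j}|s_i-s_j|\le(r_p+\lfloor n^2/4\rfloor)\vartheta .
\]
Choose $p$ with $r_p$ least. Then \eqref{index} gives \eqref{goal}. \qed

\section{Description of the cusps in degree $2$}
From now on $n=2$ and $F$ is a Hecke eigenform. A \emph{plane} means a rational Lagrangian plane.

\subsection{Coordinates at a cusp}
Fix a plane $E$. Let $M$ be the product of the primes $p\mid N$ for which $W_p$ meets the reduction of $E\cap\Lambda$ in a line. Put
\[
M'=N/M,\qquad y(E)=(M/h(E))^{1/2},\qquad R=\smat\Z\Z{M\Z}\Z .
\]
Let $R^1$ be the group of elements of $R$ of determinant $1$, and let $\bar x$ be the adjugate of a $2\times2$ matrix $x$.

By the Bruhat decomposition and the Chinese remainder theorem, we can conjugate by $\mathrm{Sp}_2(\Z)$ so that $E=\lan e_1,e_2\ran$ and each $W_p$ is $\lan e_1,e_2\ran$, $\lan e_1,f_2\ran$ or $\lan f_1,f_2\ran$. Let $N_0$ be the product of the primes of the last kind, so that $h(E)=MN_0^2/\det Y$. Now substitute $Z\mapsto ZJ^{-1}/N_0$, where $J=\smat01{-1}0$. In the new coordinates
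\[
\mc O=\begin{pmatrix}R&R\\M'R&R\end{pmatrix},\qquad\begin{pmatrix}a&b\\c&d\end{pmatrix}^*=\begin{pmatrix}\bar d&\bar b\\\bar c&\bar a\end{pmatrix},\qquad y(E)=\det(Y)^{1/2}.
\]
Symmetric matrices have become traceless matrices, and we transport the notion of positivity to them. The action $X\mapsto\alpha X\alpha^t$ becomes $X\mapsto\alpha X\bar\alpha$. The translations in $\Gamma$ form the lattice $L$ of traceless elements of $R$.

Put $\lan x,x'\ran=\tr(x\bar x')$. For $Y>0$, let $|x|_Y$ be the Hilbert--Schmidt norm of $(YJ)^{-1/2}x(YJ)^{1/2}$. This norm depends only on the ray of $Y$. It is submultiplicative, self-dual for $\lan\,,\ran$, and satisfies $|x|_Y^2\ge2|\det x|$. Both $R$ and $L$ have covolume $\asymp M$. Moreover
\begin{equation}\label{norms}
\left|\smat0b00\right|=\frac{|b|_Y}{y(E)},\qquad|u|_Y^2=\frac{\lan Y,u\ran^2}{\det Y}-2\det u\quad\text{if }\tr u=0 .
\end{equation}

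An \emph{index} is a positive element of the dual lattice
\[
L^\#=\left\{\smat{r/2}{t/M}{t'}{-r/2}:r,t,t'\in\Z\right\}.
\]
For an index $S$, the number $4M\det S$ is a positive integer. So $y_S:=\det(S)^{-1/2}\le2\sqrt M$. Write
\[
F(Z)=\sum\nolimits_Sa(S)e(\lan S,Z\ran),\qquad A(S)=M^{1/2}y_S^{k-3/2}a(S),
\]
and put $A(S)=0$ if $S$ is not an index. The function $A$ is constant on $R^1$-orbits, which we call \emph{classes}. For $p\nmid N$, the usual upper triangular representatives for $T(p)$ give, as in level one \cite{An},
\begin{equation}\label{hecke}
\lambda(p)A(S)=A(pS)+p^{-1/2}\sum\nolimits_\alpha A(\bar\alpha S\alpha/p)+A(S/p).
\end{equation}
Here $\alpha$ runs over the $p+1$ cosets in $\{\alpha\in R:\det\alpha=p\}/R^1$.

\subsection{Counting lattice points}
The \emph{block} of an index $T_0$ is $\mc T(T_0)=\{T\in L^\#:T_0/2\le T\le2T_0\}$.

\begin{lem}\label{count}
Let $T_0$ be an index, $y=y_{T_0}$, $e\mid M$ and $K>0$. Then
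\begin{gather*}
\#\{u\in L:e\mid\det u,\ |u|_{T_0}\le K\}\ll(1+K/\sqrt e)(1+K/y)^2,\\
\#\mc T(T_0)\ll M(1+y)/y^3 .
\end{gather*}
\end{lem}
\begin{proof}
The $u\in L$ with $e\mid\det u$ are those with diagonal divisible by $e$, and they form a lattice. On it the form $\lan\,,\ran$ is divisible by $e$, and has rank at most $1$ modulo each prime dividing $M$. So all binary Gram determinants are divisible by $eM$.

By \eqref{norms}, $|u|_{T_0}^2=-\lan u,u\ran$ on $T_0^\perp$. The part of our lattice in $T_0^\perp$ therefore has minimum at least $\sqrt e$ and covolume at least $\sqrt{eM}\gg y\sqrt e$. The integer $\lan T_0,u\ran$ takes $O(1+K/y)$ values, and the first bound follows.

Elements of the block have norm $O(1/y)$. By transference their number is $\ll My^{-3}\#\{u\in L:|u|_{T_0}\le y\}$, which gives the second bound.
\end{proof}

\subsection{A weighted large sieve}
Let $\Theta$ be either the trivial group or $R^1$, and put $\Gamma_\Theta=L\rtimes\Theta\subset\Gamma$. Let $\mc S$ be a $\Theta$-stable set of indices, all with $y_S\asymp y'$. Define
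\begin{gather*}
\mc S(Y)=\{S\in\mc S:S/2\le Y/\det Y\le2S\},\qquad\Omega=\{Z:\mc S(Y)\ne\emptyset\},\\
m(Z)=\#\{\gamma\in\Gamma_\Theta\backslash\Gamma:\gamma Z\in\Omega\}.
\end{gather*}
We write $\Av$ for the mean over $X$ modulo $L$.

\begin{lem}\label{weighted}
Suppose that $\Av(|f(X)|^2m(X+iY))\le\Delta\Av(|f|^2)$ for every $Y$ and every trigonometric polynomial $f$ with frequencies in $\mc S(Y)$. Then $\sum_{S\in\mc S/\Theta}|A(S)|^2\ll\Delta$.
\end{lem}
\begin{proof}
Fix $Y$, and let $f$ be the part of $\widetilde F(X+iY)$ with frequencies in $\mc S(Y)$. Then $\Av|f|^2=\Av(\widetilde F\bar f)$, so Cauchy--Schwarz gives $\Av|f|^2\le\Delta\Av(|\widetilde F|^2/m)$. Integrate against $M\det(Y)^{-3}dY$ over $Y$ modulo $\Theta$. The left side unfolds to $\asymp\sum_{\mc S/\Theta}|A(S)|^2$. The right side is $\ll\Delta\int_{\Gamma_\Theta\backslash\Omega}|\widetilde F|^2m^{-1}d\mu\ll\Delta$.
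\end{proof}

Let $D=N^\delta$, with $\delta>0$ small and fixed. Until the end of Section~\ref{siegel}, $A\la B$ means $A\ll D^{C}B$ with an absolute $C$. Call an index $S$ \emph{shallow} if $|\lan S,b\ran|\le D^3$ for some non-zero nilpotent $b\in L$.

\begin{lem}\label{overlap}
Let $\Theta=R^1$, $H=M/y'^2$ and $\Sigma=\sum_{S\in\mc S/R^1}|A(S)|^2$.
\begin{enumerate}
\item[(i)] If $H\le N^{1-\epsilon}$, then $\Sigma\ll1$.
\item[(ii)] Suppose $y'\asymp1/D$ and $\#\mc S(Y)\le B$ for all $Y$. Then $\Sigma\la1+B/M$. If no element of $\mc S$ is shallow, then $\Sigma\ll1+D^{O(1)}B/M$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $S\in\mc S(Y)$. The number $m(Z)$ is at most twice the number of $E'\in\Gamma E$ with $h(E')\ll H$. There are two kinds of $E'\ne E$.

\textit{Planes meeting $E$ in a line $\ell$.} The line corresponds to a primitive nilpotent $b\in L$. By \eqref{tau} and \eqref{norms}, $h(\ell)\asymp|\lan S,b\ran|\ge1$. On every line $E'/\ell$ with $E'\in\Gamma E$, the two lattices have the same relative index $d\mid N$. Let $v$, $w$ generate the larger lattices on two distinct such lines. Their heights are $h_1=d|v|^2$ and $h_2=d|w|^2$, and $N/d$ divides $\omega(v,w)$. So the angle between the lines is at least $N/\sqrt{h_1h_2}$. By \eqref{mult}, there are $O(H/(Nh(\ell)))$ planes $E'\ne E$ through $\ell$.

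In (i) there are thus none. In (ii) we have $H/N\ll D^2$, so there are none unless $S$ is shallow. In any case there are $\la1$, since Lemma~\ref{count} with $e=M$ leaves $\la1$ lines with $h(\ell)\ll D^2$.

\textit{Planes transversal to $E$.} Here $E'=\gamma^{-1}E$, where $\gamma$ has bottom row $(c,d)$ with $\det c\ne0$. The traceless matrix $\xi=c^{-1}d\in L/\det c$ determines $E'$. We have
\[
1\gg|\det(cZ+d)|\gg|\det c|\,y'\,(y'+|X+\xi|_Y).
\]
In (i) this is impossible, as $|\det c|y'^2\ge M'y'^2=N/H$. In (ii) it gives $|\det c|\ll D^2$ and $|X+\xi|_Y\ll D$. So the mean over $X$ of the number of these planes is $\la1/M$.

Since $\sup|f|^2\le B\Av|f|^2$, the claims follow from Lemma~\ref{weighted}.
\end{proof}

\section{Contribution of the Siegel region}\label{siegel}
Fix $0<\eta<1/100$, and take $\delta$ small enough in terms of $\eta$. Let $T_0$ be an index, and put $y=y_{T_0}$ and $\mc T=\mc T(T_0)$. In this section $|\cdot|$ means $|\cdot|_{T_0}$. Given $P$, let $\mc P$ be the set of primes in $[P,2P]$ not dividing $2N$.

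\subsection{A large sieve for the indices $p^2T$}
\begin{prop}\label{sparse}
If $y\ge N^\eta$ and $P=yD$, then $\sum_{p\in\mc P}\sum_{T\in\mc T}|A(p^2T)|^2\ll1$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{weighted} with $\Theta$ trivial and $\mc S=\{p^2T\}$. Each $S\in\mc S$ arises $O(1)$ times, since $p$ divides $4M\det S\ll N^{O(1)}$.

Cosets in $L\backslash\Gamma$ correspond to bottom rows $(c,d)$, and these satisfy $\lan c,d\ran=0$. If $Z$ and $\gamma Z$ lie in $\Omega$, both imaginary parts are $\asymp P^{-2}y^2T_0$. The formula for $\mathrm{Im}(\gamma Z)^{-1}$ then gives $|c|\ll K:=P^2/y=yD^2$ and $|cX+d|\le C$ for a constant $C$. Hence
\[
m(Z)\le\sum\nolimits_{|c|\ll K}m_c(X),\qquad m_c(X)=\#\{d\in R\cap c^\perp:|cX+d|\le C\},
\]
where $c$ runs over the lower left blocks of elements of $\Gamma$. Every element of $R$ has the form $(s+u)/2$ with $s\in\Z$ and $u\in L$, so $m_0\ll1$ by Lemma~\ref{count}. We shall show that the $c\ne0$ contribute $\la y^{-1/7}$ to $\Delta$. This suffices when $\delta$ is small.

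\smallskip\textit{Step 1: singular $c$.} Modulo a prime dividing $M$, the relations $c\bar d+d\bar c=0$ and $a\bar d+b\bar c=1$ show that one diagonal entry of $c$ vanishes only if the other does. So $\det c=0$ implies $M\mid\tr c$. Since $K=o(M)$, we get $\tr c=0$. Thus $c=jb$ with $b\in L$ primitive and nilpotent. By \eqref{norms}, $|b|\ge y$, so $|j|\ll D^2$. By Lemma~\ref{count} there are $\la1$ such $c$.

Write $f=\sum_pf_p$, where $f_p$ has frequencies in $p^2\mc T$. The function $m_c$ is invariant under translation by $\R b$. For $p\ne q$ we have $p^2\lan T,b\ran\ne q^2\lan T',b\ran$, because $0<|\lan T',b\ran|<P$. Hence $\Av(|f|^2m_c)=\sum_p\Av(|f_p|^2m_c)$.

There is $t\in L$ with $bt=b$. This is clear for $b=\smat0100$, and the general case follows on conjugating by an Atkin--Lehner matrix of level $M$. The sum $\sum_{i\bmod p^2}m_c(X+it/p^2)$ counts distinct points $d+ijb/p^2$ in a ball of radius $C$. These points preserve $\ker b$ and have integral eigenvalues, for which there are $O(1)$ choices. Those with given eigenvalues on $\ker b$ and on the quotient lie in a coset of $\Z b/p^2$. So the sum is $\ll1+p^2/y$. As $f_p$ is periodic under $L/p^2$, we obtain $\Av(|f_p|^2m_c)\ll y^{-1}\Av|f_p|^2$. The singular $c$ therefore contribute $\la1/y$.

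\smallskip\textit{Step 2: invertible $c$.} Write $c=jc_0$ with $j\ge1$ and $c_0=(s+u)/2$ primitive in $R$. Let $e$ be the greatest common divisor of $M$ and the diagonal entries of $c_0$, so that $\lan c_0,R\ran=e\Z$. The function $m_c$ is periodic under the lattice $L_c=c^{-1}(R\cap c^\perp)\supset L$ of traceless matrices. Its mean is
\[
\rho_c\asymp\covol(R\cap c^\perp)^{-1}\asymp\frac e{M|c_0|}.
\]
The integers $s$, $\det u$ and $\det c_0$ are divisible by $e$, so $|c_0|\ge\sqrt e$. By Lemma~\ref{count}, the number of $c_0$ with given $e$ and with $|c_0|\asymp K'\ll K$ is $\la(1+K'/e)K'/\sqrt e\ll K'^2/e$. Each has $O(K/K')$ multiples $c$. Hence
\begin{equation}\label{rho}
\sum\nolimits_c\rho_c\la y/M .
\end{equation}

Let $o_c(T)$ be the least $o\ge1$ with $\lan oT,L_c\ran\subset\Z$; it divides $\det c$. The Fourier coefficients of $m_c$ are at most $\rho_c$ in absolute value, and are supported on the dual of $L_c$. Given $S$ and $T$, the condition that $q^2T-S$ lie in this dual fixes $q^2$ modulo $o_c(T)$. It holds for $\la1+P/o_c(T)$ primes $q\in\mc P$. By Schur's test, the invertible $c$ contribute
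\begin{equation}\label{schur}
\la\sum\nolimits_c\rho_c\sum\nolimits_{T\in\mc T}\big(1+P/o_c(T)\big).
\end{equation}
Put $Q=y^{1/7}$, and recall that $\#\mc T\ll M/y^2$. By \eqref{rho}, the terms with $o_c(T)>Q$ give $\la1/Q$.

\smallskip\textit{Step 3: $o_c(T)\le Q$ and $e\ge Q^4$.} Left multiplication by $c$ sends $\smat\Z\Z{(M/e)\Z}\Z$ into $R$. Hence $o_c(T)T$ is an index for the level $M/e$. By Lemma~\ref{count} at that level, there are $\ll Mo^2/(ey^2)$ elements $T\in\mc T$ with $o_c(T)=o$. Summing over $o\le Q$ leaves $\ll M/(Qy^2)$ of them. By \eqref{rho}, these terms of \eqref{schur} give $\la1/Q$.

\smallskip\textit{Step 4: $o_c(T)\le Q$ and $e<Q^4$.} Fix $T$ and put $o=o_c(T)$. Since $L_c\supset L/j$, the integer $j$ divides the content of $oT$ in $L^\#$. So $j$ takes $\la Q$ values in all.

Suppose that $u\notin\R T$, and put $d=2M[u,T]$. Then $d\in L\cap c_0^\perp$, so $c_0^{-1}d\in L_c$. Using $c_0^{-1}=2(s-u)/(s^2+\det u)$ and $\lan T,d\ran=0$, we find
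\[
\lan T,c_0^{-1}d\ran=\frac{-2\lan T,ud\ran}{s^2+\det u},\qquad\lan T,ud\ran=\pm2M\det[u,T].
\]
The last number is an integer of size $N^{O(1)}$. It is non-zero, since $[u,T]$ is a non-zero vector of the definite plane $T^\perp$. Thus $s^2+\det u$ divides the non-zero integer $2o\lan T,ud\ran$. For each $u$ this leaves $\la Q$ values of $s$.

There are $\la K'$ vectors $u$ with $|u|\ll K'$. Only $\la1$ of them lie in $\R T$, as these are determined by the integer $\lan T,u\ran\ll D^2$; for these we allow all $O(K')$ values of $s$. So $\sum1/|c_0|\la Q$, the sum being over the $c_0$ that occur. Hence $\sum\rho_c\la Q^6/M$ for each $T$. These terms of \eqref{schur} give $\la PQ^6/y^2\la1/Q$.
\end{proof}

\subsection{Amplifying the Fourier coefficients}
\begin{prop}\label{block}
If $y\ge N^\eta$ or $M/y^2\le N^{1/9}$, then $\sum_{T\in\mc T}|a(T)|y_T^k\ll N^{-\delta/3}$.
\end{prop}
\begin{proof}
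Put $P=yD$ if $y\ge N^\eta$, and $P=N^{1/5}$ otherwise. We claim that
\begin{equation}\label{mass}
\sum\nolimits_{T\in\mc T}|A(T)|^2\ll(1+1/y)^2P^{-1}\log N .
\end{equation}
By Cauchy--Schwarz and Lemma~\ref{count}, the square of the sum in the proposition is $\ll(1+y)\sum_{\mc T}|A(T)|^2$. Given \eqref{mass}, this is $\ll D^{-1}\log N$ in the first case and $\ll N^{\eta+1/9-1/5}\log N$ in the second. So it suffices to prove \eqref{mass}.

For each $T$, we discard the $O(1)$ primes of $\mc P$ that divide $4M\det T$. For the other primes we solve \eqref{hecke} for $A(T)$, taking $S=T$ if $|\lambda(p)|\ge1$ and $S=pT$ otherwise. This gives
\begin{equation}\label{four}
|A(T)|^2\ll|A(p^2T)|^2+|A(pT)|^2+\frac1p\Big|\sum_\alpha A(\bar\alpha T\alpha)\Big|^2+\frac1p\Big|\sum_\alpha A(\bar\alpha T\alpha/p)\Big|^2 .
\end{equation}
We must show that the sum of the right side over $p$ and $T$ is $\ll(1+1/y)^2$.

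\textit{Multiplicities.} Regard an index $S$ as a binary quadratic form over $\Z_p$. The $\bar\alpha S\alpha$ are its restrictions to the sublattices of index $p$. If $p^2\nmid S$, at most two of them are divisible by $p^2$. With $S=pT$, this shows that the last sum in \eqref{four} has at most two non-zero terms. With $S=\bar\alpha T\alpha$, we have $T=\alpha S\bar\alpha/p^2$. So $p$ and the class of $S$ leave $O(1)$ choices for the class of $T$, and then $O(1)$ choices of $\alpha$ for each $T$. In the first three terms $p$ divides $4M\det S$, so it has $O(1)$ choices too. Finally, a class meets $\mc T$ in $\ll\#\{x\in R^1:|x|\ll1\}\ll(1+1/y)^2$ points.

For each $p$, the last term of \eqref{four} now contributes $\ll(1+1/y)^2/p$ by Lemma~\ref{overlap}(i). If $y<N^\eta$, the same lemma handles the other terms, because $MP^4/y^2\le N^{41/45}$. So assume $y\ge N^\eta$. The first term is covered by Proposition~\ref{sparse}.

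\textit{The two middle terms.} Let $\mc S$ be the union of the classes of the $pT$ and the $\bar\alpha T\alpha$, so that $y'\asymp1/D$. We claim that
\begin{equation}\label{B}
\#\mc S(Y)\la P\,\#\mc T\la M/y .
\end{equation}
For the classes of the $pT$ this is clear. Now suppose that $\bar\alpha T\alpha$ and $\bar\alpha_1T_1\alpha_1$ lie in $\mc S(Y)$, where $\alpha,\alpha_1\in R$ have determinants in $\mc P$ and $\alpha_1$ is fixed. Then $|\alpha\bar\alpha_1|\ll P$. By Lemma~\ref{count}, the traceless part of $\alpha\bar\alpha_1$ takes $\la P$ values. It determines $\alpha$ up to $O(1)$ choices, since $R\bar\alpha_1\cap\Z=\det(\alpha_1)\Z$. This proves \eqref{B}.

No $pT$ is shallow, as $p>D^3$. Suppose that $\bar\alpha T\alpha$ is shallow, with nilpotent $b$. Then $b'=\alpha b\bar\alpha$ is nilpotent and $0<|\lan T,b'\ran|\le D^3$. By Lemma~\ref{count} there are $\la1$ such $b'$. Also $b'\not\equiv0\bmod p$, so its image modulo $p$ is that of $\alpha$, and this determines $\alpha R^1$. The third term of \eqref{four} is therefore
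\[
\ll\sum_{\text{not shallow}}|A(\bar\alpha T\alpha)|^2+\frac{D^{O(1)}}P\sum_{\text{shallow}}|A(\bar\alpha T\alpha)|^2 .
\]
By Lemma~\ref{overlap}(ii) and \eqref{B}, the middle terms contribute $\ll1+D^{O(1)}/y\ll1$.
\end{proof}

\subsection{Summing the Fourier expansion}
\begin{prop}\label{reg1}
Let $|\widetilde F|$ attain its maximum at $Z$. Suppose that some plane $E$ has $y(E)\ge N^\eta$ or $h(E)\le N^{1/10}$. Then $\|F\|_\infty\ll N^{-\delta_1}$, where $\delta_1>0$ depends only on $\eta$.
\end{prop}
\begin{proof}
In the coordinates at $E$,
\[
\|F\|_\infty\le\sum\nolimits_T|a(T)|y_T^k\,w(T),\qquad w(T)=(\det T\det Y)^{k/2}e^{-2\pi\lan T,Y\ran}.
\]
Cover the indices by blocks whose centres are separated in the invariant metric on the cone. The sum over the blocks of the maximum of $w$ is
\[
\ll\int_{T=T^t>0}\det(T)^{(k-3)/2}e^{-c\tr T}dT
\]
for some $c>0$, and this is finite for $k\ge2$.

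Consider first the blocks with $\lan T_0,Y\ran\le N^{\eta/2}$. They have $y_{T_0}\ge y(E)N^{-\eta/2}$, so Proposition~\ref{block} applies with $\eta/2$ in place of $\eta$. For the other blocks we use Hecke's bound $|a(T)|y_T^k\ll\|F\|_\infty$, and $\#\mc T(T_0)\ll N^{O(1)}\lan T_0,Y\ran^3$ from Lemma~\ref{count}. By the exponential decay of $w$, they contribute $o(\|F\|_\infty)$.
\end{proof}

\section{Contribution of the Klingen region and the bulk}
Let $|\widetilde F|$ attain its maximum at $Z=g\cdot i1_2$. In this section $|\cdot|$ is again the norm attached to $Z$, and we assume that
\begin{equation}\label{hyp}
y(E)<N^\eta\quad\text{and}\quad h(E)>N^{1/10}\qquad\text{for every plane }E.
\end{equation}

\begin{lem}\label{short}
Every non-zero $x\in\mc O$ has $|x|\gg N^{-\eta}$.
\end{lem}
\begin{proof}
Let $x$ be a shortest non-zero element, and suppose $|x|<1/4$. Choose the sign so that $x_1=x\pm x^*\ne0$. Then $|x_1^2|<|x|$, so $x_1^*x_1=\pm x_1^2=0$. Thus the image of $x_1$ is isotropic, and its kernel is the orthogonal of its image. If $x_1$ has rank one, then $|x_1|\gg1$ by \eqref{tau} and Lemma~\ref{max}. If its image is a plane $E$, then $|x_1|\ge1/y(E)$ by \eqref{norms}.
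\end{proof}

We shall use the following fact several times.
\begin{enumerate}
\item[($*$)] In an \'etale $\Q$-algebra of degree at most $2$, there are $\ll\nu^\epsilon C^{O(1)}$ integers that divide $\nu$ and have all their conjugates within a factor $C$ of a given size.
\end{enumerate}
Indeed, they generate $O(\nu^\epsilon)$ ideals. Two generators of one ideal differ by a unit whose conjugates are at most $C^2$ in absolute value.

\subsection{The amplified inequality}
Let $P$ be a fixed power of $N$, and let $\mc P$ be as before. Let $\psi\in C_c^\infty(G)$ be any function for which \eqref{mean} holds at our point $g$. Put
\[
\kappa(x)=\int_G\psi(xz)\overline{\psi(z)}\,dz,\qquad\kappa_\gamma=\kappa(g^{-1}\gamma g/\sqrt\nu)\quad(\gamma\in\mc O(\nu)).
\]
By \eqref{lower} there is $j\le4$ with $\sum_{p\in\mc P}|\lambda(p^j)|\gg P/\log N$. Apply $\sum_p\mathrm{sgn}(\lambda(p^j))p^{-3j/2}T(p^j)$ to the function $x\mapsto\sum_{\gamma\in\Gamma}\psi(g^{-1}\gamma x)$, and pair the result with $\varphi$. Cauchy--Schwarz and unfolding give
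\begin{equation}\label{amp}
\frac{P^2\|F\|_\infty^2}{(\log N)^2}\ll\sum_p\sum_{\gamma\in\mc O(p^{2j})}t_p(\gamma)|\kappa_\gamma|+\sum_{p\ne q}(pq)^{-3j/2}\Big|\sum_{\gamma\in\mc O(p^jq^j)}\kappa_\gamma\Big| .
\end{equation}
Here $t_p\ge0$ is the spherical function on $\mathrm{GSp}_2(\Q_p)$ that represents $p^{-3j}T(p^j)^2$.

By \eqref{shim}, the Satake transform of $t_p$ is $O(1)$ on the tempered spectrum. So $\|t_p\|_2\ll1$ by the Plancherel formula. The double coset of a primitive integral matrix with multiplier $p^{2s}$ contains at least $p^{4s}$ single cosets. Hence
\begin{equation}\label{tp1}
t_p(p^{j-s}\gamma_1)\ll p^{-2s}\qquad(\gamma_1\in\mc O(p^{2s})\text{ primitive}).
\end{equation}
Next let $U$ be the unipotent radical of the stabilizer of a line $\ell$. The constant term of $t_p$ along $U$ has the same Satake transform as $t_p$. So it has $L^2$-norm $O(1)$ on the Levi factor, and is therefore bounded. If $\gamma$ acts on $\ell$ by $\pm p^j$, the modulus character is trivial at $\gamma$, and we get
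\begin{equation}\label{tp2}
\sum\nolimits_{u\in U(\Q_p)/U(\Z_p)}t_p(\gamma u)\ll1 .
\end{equation}

\subsection{The Klingen region}
\begin{prop}\label{reg2}
There is an absolute $\eta_1>0$ with the following property. If \eqref{hyp} holds with $\eta\le\eta_1$, and some line has $h(\ell)\le N^{\eta_1}$, then $\|F\|_\infty\ll N^{-1/500}$.
\end{prop}
\begin{proof}
Put $H=N^{\eta_1}$ and $P=N^{1/200}$. In this proof $\la$ hides absolute powers of $H$. Let $u(t)=1+tg^{-1}\tau_\ell g$ and
\[
\psi(x)=\psi_0(x)-\int_0^1\psi_0(u(t)x)\,dt .
\]
Since $F$ is cuspidal, $\int_0^1\varphi(gu(-t))\,dt=0$. So \eqref{mean} holds for $\psi$ at $g$. If $\kappa_\gamma\ne0$, then $|\gamma|\la\sqrt\nu$.

\textit{Every such $\gamma$ with $\nu\le(2P)^8$ preserves $\ell$.} Indeed, $\ell'=\gamma\ell$ has $h(\ell')\la\nu$, so $h(\ell)h(\ell')<N^{1/10}$. Let $v,v'$ and $w,w'$ generate the two lattices on $\ell$ and on $\ell'$. The integer $\omega(v,w)\omega(v',w')$ is divisible by $N$ and at most $h(\ell)h(\ell')$ in absolute value, so it vanishes. If $\ell'\ne\ell$, then $\ell+\ell'$ is a plane of height at most $h(\ell)h(\ell')$, contrary to \eqref{hyp}. Thus $\gamma$ acts on $\ell$ by an integer $a\mid\nu$, and $|a|,|\nu/a|\la\sqrt\nu$.

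\textit{The terms $p\ne q$.} Along with $\gamma$, the set $\mc O(\nu)$ contains $\gamma+i\tau_\ell=\gamma(1+i\tau_\ell/a)$ for all $i\in\Z$. For $x$ in the support of $\kappa$, the function $t\mapsto\kappa(xu(t))$ has integral zero. The length of its support and its first $17$ derivatives are $\la1$. By Poisson summation, the sum of $\kappa_{\gamma+i\tau_\ell}$ over $i$ is $\la|a|^{-16}\la\nu^{-8}$. By Lemma~\ref{short}, there are $\la\nu^8$ matrices $\gamma$ to consider. So each inner sum in the second part of \eqref{amp} is $\la1$.

\textit{The terms $p=q$.} Here $a=\pm p^j$, since $P$ exceeds the relevant power of $H$. Let $\gamma'$ be the map induced by $\gamma$ on $\ell^\perp/\ell$. It lies in an Eichler order of level $N$, and has determinant $p^{2j}$ and norm $\la p^j$. By \eqref{tau}, \eqref{mult} and \eqref{hyp}, a non-zero nilpotent element of this order has norm at least $N^{1/10}/H$.

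A commutator $\gamma'_1\gamma'_2-\gamma'_2\gamma'_1$ has trace zero, norm $\la P^8$ and determinant divisible by $N$. So it is nilpotent, and hence zero. Likewise $2\gamma'-\tr\gamma'$ is not a non-zero nilpotent. The $\gamma'$ therefore lie in one \'etale algebra, and by ($*$) there are $\la1$ of them.

The $\gamma$ with given $a$ and $\gamma'$ lie in one coset of $U(\Q)$. Two of them in the same coset of $U(\Z_p)$ differ by an element of $\Gamma$ of norm $\la1$, and there are $\la1$ such elements by Lemma~\ref{short}. By \eqref{tp2}, each $p$ contributes $\la1$ to \eqref{amp}.

Altogether $\|F\|_\infty^2\la1/P$, which suffices for small $\eta_1$.
\end{proof}

\subsection{The counting argument in the bulk}
\begin{prop}\label{reg3}
There is an absolute $\theta>0$ with the following property. Suppose that \eqref{hyp} holds and that $h(\ell)>N^{\eta_1}$ for all lines. Put $P=N^\theta$. Then for fixed $C$ and $\nu\le(2P)^8$,
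\[
\#\{\gamma\in\mc O(\nu):|\gamma|\le C\sqrt\nu\}\ll\nu N^{3\eta}.
\]
\end{prop}
\begin{proof}
Call a subspace of $\End(V)$ \emph{small} if it is spanned by elements of $\mc O$ of norm $\ll P^{O(1)}$. Let $\mk A$ be the $\Q$-algebra generated by all these $\gamma$, for all $\nu\le(2P)^8$. It is stable under $*$. It is small, being spanned by words of length at most $16$. Its radical $\mk n$ is the kernel of the integral form $\tr(xx')$, so $\mk n$ is small by Cramer's rule. Put $B=\sqrt\nu N^\eta$.

\smallskip\textit{Case 1: $\mk n\ne0$.} Let $\mk j$ be the last non-zero power of $\mk n$. It is a small $*$-stable ideal with $\mk n\mk j=0$. So $E=\mk jV$ is isotropic and $\mk A$-stable, $\mk nE=0$ and $\mk jE^\perp=0$. If $E$ were a line, \eqref{tau} would give $h(E)\ll P^{O(1)}$, which is excluded for small $\theta$. So $E$ is a plane.

The $3$-dimensional space $\mk u$ of skew elements of $\Hom(V/E,E)$ is not small. Otherwise \eqref{norms} gives $M\asymp\covol(L)\ll P^{O(1)}y(E)^3$. Then $h(E)\ll P^{O(1)}N^\eta$, contrary to \eqref{hyp}.

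The image of $\mk A$ in $\End(E)$ is semisimple. If it were all of $\End(E)$, then by duality $\mk A$ would also map onto $\End(V/E)$. The ideal $\mk j$ would then be all of $\Hom(V/E,E)$, and $\mk u$ would be small. So the image is \'etale of degree at most $2$, and by ($*$) there are $O(\nu^\epsilon)$ choices for $\gamma|_E$.

If $\gamma|_E=\gamma_0|_E$, then $\gamma_0^*\gamma-\nu$ lies in $\mk u\cap\mc O$ and has norm $O(\nu)$. These elements span at most two dimensions, so the $\gamma$ lie in an affine plane. By Lemma~\ref{short} there are $O(B^2)$ of them.

\smallskip\textit{Case 2: $\mk n=0$.} For skew $x,x'\in\mc O$ put
\[
\Phi(x,x')=4\tr([x,x']^4)-\big(\tr([x,x']^2)\big)^2 .
\]
For $p\mid N$, the commutator is traceless on $W_p$ and acts on $(\Lambda/p\Lambda)/W_p$ by the negative transpose. Hence $N\mid\Phi(x,x')$. The skew part $\mk A^-$ of $\mk A$ is small. So for small $\theta$, $\Phi$ vanishes on all combinations, with coefficients in $\{0,\dots,8\}$, of a suitable spanning set. It therefore vanishes on $\mk A^-\times\mk A^-$. On the other hand $\Phi\ne0$ when $[x,x']$ has eigenvalues $1,-1,0,0$. So $\mk A\otimes\overline\Q$ does not contain $\End(V')$ for any non-degenerate subspace $V'\ne0$.

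We claim that the $\gamma$ of multiplier $\nu$ lie in $O(\nu^\epsilon)$ subspaces of dimension at most $4$, on each of which $q(x)=\tr(x^*x)$ is non-degenerate. If $\dim\mk A\le4$, we take $\mk A$ itself.

If $\dim\mk A\ge5$, then $\mk A\otimes\overline\Q$ has a factor $M_r$, $r\ge2$, acting on $V$ with multiplicity one. By what we just proved, $*$ does not preserve this factor. So $\mk A\otimes\overline\Q=M_2\times M_2$, and $*$ exchanges the two factors. Thus $\mk A$ is a quaternion algebra over a quadratic \'etale algebra. The reduced norm $\nrd(\gamma)$ divides $\nu^2$ and has conjugates $\asymp\nu$, so by ($*$) it takes $O(\nu^\epsilon)$ values. If $\nrd(\gamma)=\nrd(\gamma_0)$, then $*$ agrees with quaternion conjugation at $\gamma_0^{-1}\gamma$. The elements where these two involutions agree form a quaternion algebra $\mk B$ over $\Q$. We have $\gamma\in\gamma_0\mk B$, and $q(\gamma_0x)=4\nu\nrd(x)$ for $x\in\mk B$. This proves the claim.

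In each of these subspaces, take a reduced basis of its intersection with $\mc O$. By Lemma~\ref{short}, the coordinates of $\gamma$ are $O(B)$, and they satisfy $q=4\nu$. In dimension at most $2$ there are $O(B^2)$ such points. In dimension $3$ or $4$ we use \cite[Theorem 1.11]{BG}. It states that a quadratic polynomial in $r$ variables, irreducible over $\Q$ and with quadratic part of rank at least $2$, has $O_{r,\epsilon}(B^{r-2+\epsilon})$ integral zeros of size at most $B$. The total is $\ll\nu^\epsilon B^{2+\epsilon}$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Fix $\eta_1$ and $\theta$ as in Propositions~\ref{reg2} and~\ref{reg3}, and put $\eta=\min(\eta_1,\theta/10,1/200)$. If \eqref{hyp} fails, apply Proposition~\ref{reg1}. If it holds and some line has $h(\ell)\le N^{\eta_1}$, apply Proposition~\ref{reg2}.

In the remaining case use \eqref{amp} with $\psi=\psi_0$ and $P=N^\theta$. By \eqref{tp1} and Proposition~\ref{reg3}, its right side is
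\[
\ll N^{3\eta}\Big(P+\sum\nolimits_{p\ne q}(pq)^{-j/2}\Big)\ll N^{3\eta}P .
\]
Hence $\|F\|_\infty\ll N^{-\theta/3}$. The theorem follows with $\delta_0=\min(\delta_1,1/500,\theta/3)$. \qed

\begin{thebibliography}{99}
\bibitem{AD} P. Anamby and S. Das, \emph{New and old Saito--Kurokawa lifts classically via $L^2$ norms and bounds on their sup-norms: level aspect}, arXiv:2403.17401.
\bibitem{An} A. N. Andrianov, \emph{Quadratic forms and Hecke operators}, Springer, 1987.
\bibitem{BH} V. Blomer and R. Holowinsky, \emph{Bounding sup-norms of cusp forms of large level}, Invent. Math. 179 (2010).
\bibitem{BP} V. Blomer and A. Pohl, \emph{The sup-norm problem on the Siegel modular space of rank two}, Amer. J. Math. 138 (2016).
\bibitem{BG} T. D. Browning and A. Gorodnik, \emph{Power-free values of polynomials on symmetric varieties}, Proc. Lond. Math. Soc. 114 (2017); arXiv:1606.06342.
\bibitem{Ch} H. Chen, \emph{Maximal slope of tensor product of Hermitian vector bundles}, J. Algebraic Geom. 18 (2009); arXiv:0706.0690.
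\bibitem{CMS} F. Comtat, J. Marzec-Ballesteros and A. Saha, \emph{Bounds on Fourier coefficients and global sup-norms for Siegel cusp forms of degree 2}, J. Lond. Math. Soc. 111 (2025).
\bibitem{Da} S. Das, \emph{$L^\infty$-sizes of the spaces Siegel cusp forms of degree $n$ via Poincar\'e series}, arXiv:2406.19335.
\bibitem{Du} W. Duke, \emph{The dimension of the space of cusp forms of weight one}, Int. Math. Res. Not. (1995).
\bibitem{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).
\bibitem{HT} G. Harcos and N. Templier, \emph{On the sup-norm of Maass cusp forms of large level. III}, Math. Ann. 356 (2013).
\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem{KNS} I. Khayutin, P. Nelson and R. Steiner, \emph{Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi 12 (2024).
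\bibitem{Kl} H. Klingen, \emph{Introductory lectures on Siegel modular forms}, Cambridge University Press, 1990.
\bibitem{KM} J. Kramer and A. Mandal, \emph{Uniform sup-norm bounds on average for Siegel cusp forms}, arXiv:2310.05334v1.
\bibitem{Sh} G. Shimura, \emph{On modular correspondences for $Sp(n,\Z)$ and their congruence relations}, Proc. Nat. Acad. Sci. USA 49 (1963).
\bibitem{SV} L. Silberman and A. Venkatesh, \emph{Entropy bounds and quantum unique ergodicity for Hecke eigenfunctions on division algebras}, Contemp. Math. 739 (2019).
\bibitem{To1} R. Toma, \emph{Hybrid bounds for the sup-norm of automorphic forms in higher rank}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{To2} R. Toma, \emph{The sup-norm problem for newforms of large level on $\mathrm{PGL}(n)$}, preprint, 2024.
\end{thebibliography}
\end{document}
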